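# Parabolic–singular Koszul duality for all Coxeter groups and all parabolic subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove parabolic–singular Koszul duality for an arbitrary Coxeter system $(W,S)$ of finite rank and arbitrary subsets $I,J\subseteq S$. The groups $W_I$ and $W_J$ may be infinite. We also prove Soergel's conjecture for $W/W_J$ for every $J$. Consequently the associated algebras are Koszul, and Deodhar's spherical Kazhdan–Lusztig polynomials always have nonnegative coefficients.

## 1. Introduction

### Previous results

Sauerwein [Sa] proved that $\mathbb R\otimes_R\operatorname{End}^\bullet(\bigoplus_xB_x)$ is a self-dual Koszul algebra when $W$ is finite dihedral. This algebra is the member $I=J=\emptyset$ of a family indexed by a parabolic type $I$ and a singular type $J$. The best results I know are the following.

* For $I=J=\emptyset$, Koszul duality was proved by Makisumi [Ma] for finite Coxeter groups and by Riche–Vay [RV] for general Coxeter groups.
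* With $I$ or $J$ nonempty, it was known in Lie-theoretic settings, for finite $W_I$ and $W_J$. These are finite Weyl groups [BGS, Ba], affine Weyl groups [SVV], and Kac–Moody groups with one subset empty [BY, AMRW].
* Soergel's conjecture was proved by Elias–Williamson [EW], and Patimo [Pa] extended their Hodge theory to finite $W_J$. Libedinsky–Williamson proved positivity of antispherical Kazhdan–Lusztig polynomials, and left open the spherical case with $W_J$ infinite [LW2, §1.1]. Geometric methods are available for Kac–Moody Weyl groups [De, KT].

Categories attached to arbitrary parabolic quotients were considered earlier by Dyer [Dy].

### Definitions

Let $S$ be finite. Let $\mathfrak h$ be a realization of $(W,S)$ over a field $k$, with nonzero roots $\alpha_s$ and coroots $\alpha_s^\vee$. Put $R=\operatorname{Sym}(\mathfrak h^*)$ with $\deg\mathfrak h^*=2$, and let $Q$ be its fraction field. We write $M(1)_i=M_{i+1}$ and $B_s=R\otimes_{R^s}R(1)$. Juxtaposition denotes $\otimes_R$.

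A Bott–Samelson bimodule $M=B_{s_1}\cdots B_{s_n}$ has a canonical decomposition $Q\otimes_RM=\bigoplus_{w\in W}M^w$. Here $B_s^e$ and $B_s^s$ are lines, $(MN)^w=\bigoplus_{xy=w}M^x\otimes_QN^y$, and $mf=w(f)m$ on $M^w$.

For $J\subseteq S$, take as morphisms the homogeneous left $R$-linear maps preserving the coarser decomposition indexed by $W/W_J$. Adjoin shifts, finite sums and summands, and call the result $\mathcal S_J$. Then $\mathcal S=\mathcal S_\emptyset$ is the Hecke category in Abe's form [Ab], and it acts on $\mathcal S_J$ on the left.

Define $\mathcal M_{I,J}$ from $\mathcal S_J$ by applying $k\otimes_R-$ to graded Hom spaces and killing all objects $B_sM$ with $s\in I$. Put
$$\mathcal K_{I,J}(\mathfrak h)=K^b(\mathcal M_{I,J}),\qquad \langle1\rangle=(-1)[1].$$

Let $D_{I,J}$ be the set of $x$ that are minimal in $W_IxW_J$ and satisfy $W_I\cap xW_Jx^{-1}=\{e\}$, with the Bruhat order. Thus $D_{\emptyset,J}=W^J$. We will see that the indecomposable objects of $\mathcal S_J$ are $B_x(n)$ with $x\in W^J$, and those of $\mathcal M_{I,J}$ are $B_x(n)$ with $x\in D_{I,J}$.

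The Rouquier complexes are
$$\Delta_s=[B_s\xrightarrow{\mu_s}R(1)],\qquad \nabla_s=[R(-1)\xrightarrow{\delta_s}B_s],$$
with $B_s$ in degree $0$. Their products along a reduced word for $x$ are denoted $\Delta_x$ and $\nabla_x$. We use the same symbol for an object and its images under $K^b(\mathcal S)\to K^b(\mathcal S_J)\to\mathcal K_{I,J}$.

The *Soergel realization* is the real realization of minimal dimension with $\langle\alpha_s,\alpha_t^\vee\rangle=-2\cos(\pi/m_{st})$ and with linearly independent roots and coroots [So]. It is reflection faithful and isomorphic to its dual. For finite $W$ it is the geometric representation.

### New results

Admissible realizations are defined in §2. They include every realization covered by [RV], in any characteristic, and the Soergel realization of every Coxeter system.

**Theorem A.** *Let $\mathfrak h$ be admissible. For all $I,J\subseteq S$ there is a $k$-linear triangulated equivalence*
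$$\kappa:\mathcal K_{I,J}(\mathfrak h)\longrightarrow\mathcal K_{J,I}(\mathfrak h^*)$$
*with $\kappa\circ(1)\cong\langle1\rangle\circ\kappa$, and with $\kappa\Delta_x\cong\Delta_{x^{-1}}$ and $\kappa\nabla_x\cong\nabla_{x^{-1}}$ for $x\in D_{I,J}$.*

**Theorem B.** *Use the Soergel realization. For every $J\subseteq S$ and $x\in W^J$, the character of $B_x\in\mathcal S_J$ is Deodhar's Kazhdan–Lusztig basis element $\underline m_x=\sum_y m_{y,x}m_y$ of the spherical module. In particular $m_{y,x}\in\mathbb N[v]$.*

Below, an *ideal* of a poset is a lower set. For a finite ideal $X\subseteq D_{I,J}$ put
$$A_{I,J}(X)=\operatorname{End}^\bullet_{\mathcal M_{I,J}}\Big(\bigoplus_{x\in X}B_x\Big).$$
We omit $X$ when $W$ is finite and $X=D_{I,J}$. Write $E(A)=\operatorname{Ext}^\bullet_A(A_0,A_0)$, computed in right modules.

**Theorem C.** *Use the Soergel realization, and let $I,J,X$ be arbitrary.*

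1. *$A_{I,J}(X)$ is quasi-hereditary and Koszul, and its left and right standard modules have linear projective resolutions.*
2. *$E(A_{I,J}(X))$ is isomorphic, as a graded algebra, to the Ringel dual of $A_{J,I}(X^{-1})$.*
3. *If $W$ is finite and $J^*=w_0Jw_0$, then $E(A_{I,J})\cong A_{J^*,I}$.*

Sauerwein's theorem is the case of dihedral $W$ and $I=J=\emptyset$. Theorem A takes the known case $I=J=\emptyset$ as input. Theorems B and C(1) do not use that input.

## 2. Quoted results and first consequences

Write
$$\operatorname{HOM}(M,N)=\bigoplus_{i,n}\operatorname{Hom}(M,N(n)[i]).$$
Call this space *pure* if only $i=0$ contributes. An object has a *flag* with given factors if it is an iterated extension of grading shifts $(n)$ of those factors. In a graded rank $\operatorname{grk}$, a generator of degree $d$ contributes $v^d$.

We call $\mathfrak h$ *admissible* if (R1) and (R2) hold for $\mathfrak h$ and $\mathfrak h^*$, and (K) holds.

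* **(R1)** In $K^b(\mathcal S)$, the $\Delta_s$ satisfy the braid relations up to isomorphism, and $\nabla_s$ is a two-sided inverse of $\Delta_s$.
* **(R2)** In $K^b(\mathcal S)$, $\operatorname{HOM}(\Delta_x,\nabla_y)$ is zero for $x\ne y$. For $x=y$ it is free over $R$ on one generator of bidegree $(0,0)$.
* **(K)** Theorem A holds for $I=J=\emptyset$.

For reflection faithful realizations, (R1) is in [Ro] and (R2) is [LW1, Theorem 1.1]. For the realizations of [RV], both are in [ARV, §6], via Abe's equivalence with the diagrammatic category. Statement (K) is the self-duality theorem of [RV], followed by exchanging the left and right $R$-actions.

When $W$ has a parabolic subgroup of type $H_3$, [RV] assumes the existence of the diagrammatic $H_3$ relation. That relation is supplied by the preprint [Ne]. For finite $W$ and its geometric representation, one can instead take (K) from [Ma].

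We use the following standard rank-one facts.

* Up to shifts, $B_s$ is a Frobenius algebra object with unit $\delta_s$ and counit $\mu_s$. In particular it is self-dual.
* $\operatorname{Hom}^\bullet(B_s,R)=R\mu_s$ and $\mu_s\delta_s=\alpha_s$.
* The maps $\mu_s$ and $\delta_s$ split as maps of left modules, and as maps of right modules.
* $B_s\Delta_s\cong\Delta_sB_s\cong B_s(-1)$, and $B_s\nabla_s\cong\nabla_sB_s\cong B_s(1)$.

We also use the standard facts on cosets, due to Deodhar and Kilmoyer.

* If $x\in W^J$ and $s\in S$, then either $sx\in W^J$, or $sx=xt>x$ with $t\in J$.
* Every $w$ can be written $uxu'$ with lengths adding, where $u\in W_I$, $u'\in W_J$, and $x$ is minimal in its double coset. The map $w\mapsto x$ preserves the Bruhat order.
* For such $x$, the group $W_I\cap xW_Jx^{-1}$ is generated by $I\cap xJx^{-1}$.

Fix a reduced word $\underline x$ for each $x$. Let $c_x$ be the composite of the evident chain maps $\Delta_x\to B_{\underline x}\to\nabla_x$. It is an isomorphism on $x$-components, so it is a generator in (R2).

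**Lemma 2.1.** *The following hold in $K^b(\mathcal S)$. Parts (a)–(d) also hold for $\nabla$, with the shifts in (b) reversed.*

(a) *If $sx=xt>x$ with $s,t\in S$, then $B_s\Delta_x\cong\Delta_xB_t$.*

(b) *$B_s\Delta_x$ is an extension of $\Delta_{sx}$ and $\Delta_x(\pm1)$, with sign $+$ exactly when $sx>x$. The same holds for right multiplication.*

(c) *For any $I$, each Bott–Samelson bimodule has a flag with factors $B\Delta_x$, where $B$ is a Bott–Samelson bimodule in letters from $I$ and $x$ is minimal in $W_Ix$.*

(d) *The cones of $\Delta_x\to B_{\underline x}$ and $B_{\underline x}\to\nabla_x$ lie in the triangulated category generated by the $\Delta_y(n)$ with $y<x$.*

(e) *If $N$ has a $\nabla$-flag, its underlying complex of left $R$-modules has cohomology only in degree $0$. The module $H^0(N)$ is free, and its nonzero components are indexed by the elements occurring in the flag.*

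*Proof.* The object $B_t$ is the cone of a generator of the one-dimensional space $\operatorname{Hom}(R\langle-1\rangle,\Delta_t)$. Since $\Delta_x$ is invertible, both objects in (a) are cones of nonzero elements of the one-dimensional space $\operatorname{Hom}(\Delta_x\langle-1\rangle,\Delta_{xt})$. This proves (a).

Part (b) follows from the triangle $\Delta_s\to B_s\to R(1)$ and the isomorphism $B_s\Delta_s\cong B_s(-1)$.

For (c), argue by induction, multiplying a factor $B\Delta_x$ on the right by $B_t$. Use (b) if $xt$ is minimal in $W_Ixt$, and (a) otherwise.

The cones in (d) are built from Bott–Samelson bimodules of proper subwords of $\underline x$, so (b) applies. The arguments for $\nabla$ are the same.

Part (e) holds for $\nabla_s$, then for $\nabla_x$ by the Künneth formula, and then for extensions. ∎

## 3. Stratified categories

This section is a form of Ringel's tilting theory [Ri]. Let $\Lambda$ be $R$ or $k$. Let $\mathcal M$ be $\mathcal S_J$ or $\mathcal M_{I,J}$ respectively, and put $\mathcal K=K^b(\mathcal M)$. The category $\mathcal M$ is Krull–Schmidt, with finite-dimensional degree-zero Hom spaces.

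Let $D\subseteq W$. For an ideal $X\subseteq D$, let $\mathcal K_X$ be the thick subcategory generated by the $\Delta_x(n)$ with $x\in X$. Say that $\mathcal K$ is *stratified by $D$* if the following hold for $x,y\in D$.

* **(S1)** $\operatorname{HOM}(\Delta_x,\nabla_y)$ is zero for $x\neq y$, and is free over $\Lambda$ on $c_x$ for $x=y$.
* **(S2)** The cones of $\Delta_x\to B_{\underline x}$ and $B_{\underline x}\to\nabla_x$ lie in $\mathcal K_{<x}$.
* **(S3)** Each Bott–Samelson object has a $\Delta$-flag and a $\nabla$-flag, with indices in $D$.

By §2, $K^b(\mathcal S)$ is stratified by $W$.

By (S2), $\mathcal K_X$ is also generated by the $\nabla_x(n)$ with $x\in X$. Hence
$$\operatorname{HOM}(\Delta_x,\mathcal K_X)=0=\operatorname{HOM}(\mathcal K_X,\nabla_x)\quad(x\notin X),\qquad \operatorname{HOM}(\Delta_x,\Delta_x)=\Lambda.$$

**Lemma 3.1.** *Suppose $\mathcal K$ is stratified by $D$.*

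(a) *Let $x$ be maximal in a finite ideal $X$. Let $M\in\mathcal K_X$ have $\operatorname{HOM}(\Delta_x,M)$ pure and free, and let $a:\bigoplus_j\Delta_x(n_j)\to M$ be given by a homogeneous basis. There is a unique $b:M\to\bigoplus_j\nabla_x(n_j)$ with $ba=\bigoplus c_x$. The cones of $a$ and $b$ lie in $\mathcal K_{X\setminus\{x\}}$.*

(b) *$M$ has a $\nabla$-flag if and only if all $\operatorname{HOM}(\Delta_y,M)$ are pure and free. Dually, it has a $\Delta$-flag if and only if all $\operatorname{HOM}(M,\nabla_y)$ are. Thus all objects of $\mathcal M$ have both flags. In (a), $\operatorname{cone}(a)$ has a $\Delta$-flag if $M$ does, and $\operatorname{cone}(b)[-1]$ has a $\nabla$-flag if $M$ does.*

(c) *If $M$ has a $\Delta$-flag and $N$ has a $\nabla$-flag, then $\operatorname{HOM}(M,N)$ is pure and free, of graded rank*
$$\sum_y\operatorname{grk}\operatorname{HOM}(M,\nabla_y)\cdot\operatorname{grk}\operatorname{HOM}(\Delta_y,N).$$

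(d) *For any ideal $X$ there is a functorial triangle $N_X\to N\to N^X$ with $N_X\in\mathcal K_X$ and $\operatorname{HOM}(\mathcal K_X,N^X)=0$. Both functors are triangulated. If $N$ has a $\nabla$-flag, so do $N_X$ and $N^X$, with indices inside and outside $X$ respectively.*

(e) *$B_{\underline x}$ has a unique indecomposable summand $B_x$ with $\operatorname{HOM}(\Delta_x,B_x)\neq0$. The $B_x(n)$ represent the indecomposable objects of $\mathcal M$ without repetition.*

*Proof.* Recall the following standard fact. If $\mathcal A,\mathcal B$ are triangulated subcategories with $\operatorname{Hom}(\mathcal A,\mathcal B)=0$, then each object $N$ of their triangulated hull lies in a functorial triangle $A\to N\to B$ with $A\in\mathcal A$ and $B\in\mathcal B$.

(a) Put $Y=X\setminus\{x\}$ and $C=\operatorname{cone}(a)$. Then $\operatorname{HOM}(\Delta_x,C)=0$. The object $C$ is a retract of the middle term of a triangle $C_1\to C'\to C_2$, with $C_1$ built from shifts of $\Delta_x$ and $C_2\in\mathcal K_Y$. The retraction vanishes on $C_1$, so it factors through $C_2$. Thus $C\in\mathcal K_Y$ and $\operatorname{HOM}(C,\nabla_x)=0$. This gives the existence and uniqueness of $b$. The octahedral axiom gives $\operatorname{cone}(b)\in\mathcal K_Y$.

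(b) Necessity follows from (S1). By (S3), each $M$ lies in $\mathcal K_X$ for some finite $X$. Replacing $M$ by $\operatorname{cone}(b)[-1]$ kills $\operatorname{HOM}(\Delta_x,M)$ and leaves the other $\operatorname{HOM}(\Delta_y,M)$ unchanged. Sufficiency follows by induction on $|X|$. The dual criterion is symmetric, and the remaining assertions follow from the two criteria.

(c) Use (S1) and induction on the flags.

(d) By (b), the $\nabla_y(n)$ generate $\mathcal K$ without taking summands. Apply the recalled fact to those with $y\in X$ and those with $y\notin X$.

(e) By (S2), $\operatorname{HOM}(\Delta_x,B_{\underline x})=\Lambda$. This defines $B_x\in\mathcal K_{\le x}$, and the $B_x(n)$ are distinguished by their flags.

Let $M$ be indecomposable and let $x$ be maximal among the indices of its $\nabla$-flag. After shifting $M$, a homogeneous basis of $\operatorname{HOM}(\Delta_x,M)$ contains an element $a_1$ of degree $0$. Let $a':\Delta_x\to B_x$ be a generator. By (b) and (c), there is no obstruction to finding $f:M\to B_x$ and $g:B_x\to M$ with $fa_1=a'$ and $ga'=a_1$. Then $gf$ is not nilpotent, so it is invertible. Hence $M\cong B_x$. ∎

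## 4. The singular category

For $t\in J$, the maps $\mu_t$ and $\delta_t$ split in $\mathcal S_J$. Thus $B_t\cong R(1)\oplus R(-1)$, $\Delta_t\cong R(-1)$ and $\nabla_t\cong R(1)$ in $K^b(\mathcal S_J)$. For $x\in W^J$ and $u\in W_J$ we get
$$\Delta_{xu}\cong\Delta_x(-\ell(u)),\qquad\nabla_{xu}\cong\nabla_x(\ell(u)).\tag{4.1}$$
If $sx\notin W^J$, Lemma 2.1(a) gives
$$B_s\Delta_x\cong\Delta_x(1)\oplus\Delta_x(-1),\qquad B_s\nabla_x\cong\nabla_x(1)\oplus\nabla_x(-1).\tag{4.2}$$

**Proposition 4.1.** *$K^b(\mathcal S_J)$ is stratified by $W^J$.*

*Proof.* Conditions (S2) and (S3) follow from Lemma 2.1 and (4.1).

For (S1), write $\operatorname{HOM}_J$ for morphisms in $K^b(\mathcal S_J)$. For $M\in\mathcal S$ put $\Gamma M=M\cap\bigoplus_{u\in W_J}M^u$. Then $\operatorname{HOM}_J(R,N)=H^*(\Gamma N)$ for $N\in K^b(\mathcal S)$. Apply Lemma 3.1(d) in $K^b(\mathcal S)$ to the ideal $X=W_J$. We claim that
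$$\operatorname{HOM}_J(R,N^X)=0\quad\text{for all }N.\tag{4.3}$$

The left side is a cohomological functor of $N$, so we may assume $N\in\mathcal S$. Lemma 2.1(e) gives an exact sequence
$$0\to H^0(N_X)\to N\to H^0(N^X)\to0.$$
The first term has components only in $W_J$. The last is free and has no components in $W_J$. Therefore $H^0(N_X)=\Gamma N$. The object $N_X$ is represented by a complex whose terms have components only in $W_J$, and $\Gamma$ does not change this complex. So $\Gamma N_X\to\Gamma N$ is a quasi-isomorphism, which proves (4.3).

Now let $x,y\in W^J$ and $N=\nabla_{x^{-1}}\nabla_y$. For $u\in W_J$ we have $\operatorname{HOM}(\Delta_u,N)=\operatorname{HOM}(\Delta_{xu},\nabla_y)$. By (R2), $N_X=0$ if $x\ne y$, and $N_X\cong R$ via $c_x$ if $x=y$. By (4.3), the map $\operatorname{HOM}(R,N)\to\operatorname{HOM}_J(R,N)$ is therefore bijective. Acting by the invertible object $\Delta_x$ shows that
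$$\operatorname{HOM}(\Delta_x,\nabla_y)\to\operatorname{HOM}_J(\Delta_x,\nabla_y)$$
is bijective. ∎

## 5. The parabolic quotient

Fix $I$ and $J$. Put $D=D_{I,J}$, and let $q:K^b(\mathcal S_J)\to\mathcal K_{I,J}$ be the natural functor. Call an object of $K^b(\mathcal S_J)$ *negligible* if it is a summand of $B_sM$ for some $s\in I$ and some complex $M$.

The flags in the next lemma correspond to the hybrid basis of Grojnowski–Haiman [GH]. See [XZ] for a bimodule version.

**Lemma 5.1.** (a) *In $K^b(\mathcal S_J)$, each Bott–Samelson object has a flag whose factors are either $\Delta_x$ with $x\in D$, or negligible objects having a $\Delta$-flag. The same holds for $\nabla$.*

(b) *Let $G$ be a triangulated functor on $K^b(\mathcal S_J)$ that kills negligible objects. Write $w=uxu'$ as in §2. Then*
$$G\Delta_w\cong G\big(\Delta_x\langle-\ell(u)\rangle(-\ell(u'))\big),\qquad G\nabla_w\cong G\big(\nabla_x\langle\ell(u)\rangle(\ell(u'))\big).$$
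*Both vanish if $x\notin D$.*

*Proof.* If $x$ is minimal in its double coset and $x\notin D$, then $sx=xt$ for some $s\in I$ and $t\in J$. So $\Delta_x$ and $\nabla_x$ are negligible by (4.2). Part (a) now follows from Lemma 2.1(b), (c) and (4.1). Part (b) follows from (4.1) and the triangles defining $\Delta_s$ and $\nabla_s$ for $s\in I$. ∎

**Proposition 5.2.** *Let $M,N\in K^b(\mathcal S_J)$ satisfy $\operatorname{HOM}(\Delta_uM,N)=0$ for all $u\in W_I\setminus\{e\}$.*

(i) *If $\operatorname{HOM}(M,N)=0$, then $\operatorname{HOM}(qM,qN)=0$.*

(ii) *If $\operatorname{HOM}(M,N)$ is free over $R$ on a morphism $c$, then $q(c)$ is a $k$-basis of $\operatorname{HOM}(qM,qN)$.*

*Consequently $\mathcal K_{I,J}$ is stratified by $D$.*

*Proof.* For $x,y\in D$, the pair $(\Delta_x,\nabla_y)$ satisfies the hypotheses by Proposition 4.1, because $ux\in W^J\setminus D$ for $u\in W_I\setminus\{e\}$. So the last assertion follows from (i), (ii) and Lemma 5.1.

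Let $\mathcal B\subseteq\mathcal S$ consist of the Bott–Samelson bimodules in letters from $I$, with morphisms of all degrees. A *$\mathcal B$-module* is a graded linear contravariant functor from $\mathcal B$ to graded vector spaces. These form an abelian category. The shifts of the modules $P_B=\operatorname{Hom}^\bullet(-,B)$ are projective generators. Using the maps $\delta_s$, define a right exact functor
$$\tau H=\operatorname{coker}\Big(\bigoplus_{s\in I}H(B_s)\to H(R)\Big).$$

For $M,N\in\mathcal S_J$ let $H_{M,N}(B)=\operatorname{Hom}^\bullet(BM,N)$. By the unit axiom, every map $M\to B_sM'$ factors through $\delta_s\otimes1:M\to B_sM$. Therefore
$$\operatorname{Hom}^\bullet(qM,qN)=k\otimes_R\tau H_{M,N}.$$
For the same reason, $\tau P_B=0$ if the word of $B$ is nonempty. Also $\tau P_R=R_I$, where $R_I=R/(\alpha_s:s\in I)$.

For complexes $M,N$, the same definition gives a bounded complex $H_{M,N}$ of $\mathcal B$-modules. Put $\mathbb T(M,N)=\mathbf L\tau(H_{M,N})$. This is a complex of $R_I$-modules, and $\mathbb T$ is triangulated in each variable.

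*Step 1: $\mathbb T(M,N)=0$ if $M$ or $N$ is negligible.* For $s\in I$, consider the exact functors
$$\theta H=H(-\cdot B_s),\qquad\theta'H=H(B_s\cdot-).$$
Self-duality of $B_s$ gives $\theta P_B\cong P_{BB_s}$ and $\theta'P_B\cong P_{B_sB}$. These are projective and killed by $\tau$. Hence $\mathbf L\tau\circ\theta=\mathbf L\tau\circ\theta'=0$. It remains to note that $H_{B_sM,N}=\theta H_{M,N}$ and $H_{M,B_sN}\cong\theta'H_{M,N}$.

*Step 2: computing $\mathbb T$ under the hypotheses.* In case (ii), consider
$$\operatorname{HOM}(B,R)\to\operatorname{HOM}(BM,N),\qquad f\mapsto f\otimes c.$$
It is bijective for $B=\Delta_u$ with $u\in W_I$, by (R2) and the hypotheses. Each $B\in\mathcal B$ has a flag with these factors. So $c$ induces a quasi-isomorphism $P_R\to H_{M,N}$, and $\mathbb T(M,N)\cong R_I$. In case (i), the same argument shows that $H_{M,N}$ is acyclic, so $\mathbb T(M,N)=0$.

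*Step 3: comparing $\mathbb T$ with $\tau$.* Let $M',N'$ be Bott–Samelson objects. Apply Steps 1 and 2 to the flags of Lemma 5.1(a). They show that $\mathbb T(M',N')$ has cohomology only in degree $0$, and that this cohomology is free over $R_I$. This passes to sums and summands. So for all $M',N'\in\mathcal S_J$, the module $H_{M',N'}$ is $\tau$-acyclic and $\tau H_{M',N'}$ is free over $R_I$.

For complexes it follows that $\mathbb T(M,N)=\tau H_{M,N}$, a bounded complex of free $R_I$-modules. The quasi-isomorphisms of Step 2 therefore survive $k\otimes_{R_I}-$. This proves (i) and (ii). ∎

For $x\in D$, the cone of $q\Delta_x\to qB_x$ lies in $\mathcal K_{<x}$. So $qB_x$ is nonzero, and its endomorphism ring is a quotient of a local ring. It is therefore the indecomposable object $B_x$ of $\mathcal M_{I,J}$.

**Lemma 5.3 (recognition).** *Let $\mathcal K'$ be a $k$-linear triangulated category with an autoequivalence $\{1\}$, used to define $\operatorname{HOM}$ and purity there. Let $G:K^b(\mathcal S_J)\to\mathcal K'$ be $k$-linear and triangulated, with $G\circ(1)\cong\{1\}\circ G$. Assume:*

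1. *$G$ kills multiplication by elements of $R$ of positive degree.*
2. *$G$ kills negligible objects.*
3. *For $x,y\in D$, the space $\operatorname{HOM}(G\Delta_x,G\nabla_y)$ is zero if $x\ne y$ and has basis $G(c_x)$ if $x=y$.*

*Then $G$ induces a fully faithful functor $\mathcal M_{I,J}\to\mathcal K'$, and $\operatorname{HOM}(GM,GN)$ is pure for $M,N\in\mathcal S_J$.*

*Proof.* By (1) and (2), $G|_{\mathcal S_J}$ factors through $\mathcal M_{I,J}$. It suffices to consider Bott–Samelson objects $M,N$. Choose the flags of Lemma 5.1(a), of type $\Delta$ for $M$ and type $\nabla$ for $N$.

For any pair of factors $M',N'$, the map
$$\operatorname{HOM}(M',N')\to\operatorname{HOM}(GM',GN')$$
is a surjection of pure spaces, by Lemma 3.1(c) and assumptions (2) and (3). The long exact sequences therefore break into short exact sequences, and the same statement holds for $M,N$.

Moreover, $\dim\operatorname{HOM}(GM,GN)$ is the number of pairs of non-negligible factors with the same index. The functor $q$ also satisfies (1)–(3), so this number equals $\dim\operatorname{HOM}(qM,qN)$. The surjection $\operatorname{HOM}(qM,qN)\to\operatorname{HOM}(GM,GN)$ is thus bijective. ∎

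## 6. Proof of Theorem A

**Lemma 6.1.** *In $\mathcal K_{I,J}$, if $x<sx$ both lie in $D_{I,J}$, then $\operatorname{HOM}(\Delta_x,B_s\Delta_x)$ has basis $\delta_s\otimes1:\Delta_x(-1)\to B_s\Delta_x$. If $x<xs$ both lie in $D_{I,J}$, then $\operatorname{HOM}(\Delta_x,\Delta_xB_s)$ has basis $1\otimes\delta_s$.*

*Proof.* Consider the commutative square
$$\begin{array}{ccc}\Delta_x(-1)&\longrightarrow&B_s\Delta_x\\ \downarrow&&\downarrow\\ \nabla_x(-1)&\longrightarrow&B_s\nabla_x.\end{array}$$
The left map induces an isomorphism on $\operatorname{HOM}(\Delta_x,-)$. So does the bottom map, whose cone is $\nabla_{sx}$.

By Lemma 2.1, the cone of the right map is built from the $\nabla_y$ and $\nabla_{sy}$ with $y<x$ in $W$. These indices differ from $x$ and have length at most $\ell(x)$, so they lie outside $W_IxW_J$. By Lemma 5.1(b), $\operatorname{HOM}(\Delta_x,-)$ kills this cone too.

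Hence the top map induces an isomorphism. The second assertion is proved in the same way. ∎

Call an equivalence with the properties in Theorem A a *duality*. Since $\langle1\rangle=(-1)[1]$, a duality also satisfies $\kappa\circ\langle1\rangle\cong(1)\circ\kappa$. So the inverse of a duality is a duality.

Deducing parabolic duality from regular duality follows the pattern of [BY, AMRW]. The next proposition allows a singular source, so it can be applied twice.

**Proposition 6.2.** *If there is a duality $\kappa_0:\mathcal K_{\emptyset,J}(\mathfrak h)\to\mathcal K_{J,\emptyset}(\mathfrak h^*)$, then for every $I$ there is a duality $\mathcal K_{I,J}(\mathfrak h)\to\mathcal K_{J,I}(\mathfrak h^*)$.*

*Proof.* Put $\mathcal K'=\mathcal K_{J,I}(\mathfrak h^*)$. Let $r:\mathcal K_{J,\emptyset}(\mathfrak h^*)\to\mathcal K'$ be induced by $\mathcal S\to\mathcal S_I$. Let $G$ be the composite
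$$K^b(\mathcal S_J)\to\mathcal K_{\emptyset,J}(\mathfrak h)\xrightarrow{\kappa_0}\mathcal K_{J,\emptyset}(\mathfrak h^*)\xrightarrow{r}\mathcal K'.$$
We apply Lemma 5.3 with $\{1\}=\langle1\rangle$. Condition (1) is clear. Condition (3) follows from Proposition 5.2, because $\kappa_0(c_x)$ is a nonzero multiple of $c_{x^{-1}}$.

*Condition (2).* It suffices to show $G(B_s\Delta_x)=0$ for $s\in I$ and $x\in W^J$. Since $B_s\Delta_s\cong B_s(-1)$, we may assume $sx>x$. Put $z=x^{-1}$.

If $sx\notin W^J$, then $W_I\cap xW_Jx^{-1}\ne\{e\}$. Lemma 5.1(b) gives $G\Delta_x=r\Delta_z=0$, and (4.2) finishes this case.

Suppose $sx\in W^J$. In $\mathcal K_{\emptyset,J}(\mathfrak h)$, the object $B_s\Delta_x$ is the cone of a map $f:\Delta_x\langle-1\rangle\to\Delta_{sx}$. If $f$ were zero, $\Delta_x(1)$ would be a summand of $B_s\Delta_x$, contrary to Lemma 6.1. Hence
$$g=\kappa_0(f):\Delta_z(-1)\to\Delta_{zs}$$
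is nonzero.

Consider the triangle $\Delta_z\langle-1\rangle\to\Delta_{zs}\xrightarrow{j}\Delta_zB_s$. Since $\operatorname{HOM}(\Delta_z,\Delta_z)=k$, we have $\operatorname{Hom}(\Delta_z(-1),\Delta_z\langle-1\rangle)=0$. Thus $jg\ne0$. By Lemma 6.1, $jg$ is a nonzero multiple of $1\otimes\delta_s$.

Because $s\in I$, the map $\delta_s$ is split injective in $\mathcal S_I$. So $r(jg)$, and hence $r(g)$, is split injective. Its source and target are both isomorphic to $r\Delta_z(-1)$. By Lemma 5.1(b), this object is zero or has endomorphism ring $k$. Thus $r(g)$ is invertible, and $G(B_s\Delta_x)=0$.

*Extension to complexes.* Consider the dg category of bounded complexes underlying $\mathcal K'$. Let $\mathcal E$ be its full dg subcategory on the objects isomorphic to some $GM$ with $M\in\mathcal S_J$. By Lemma 5.3, its Hom complexes have cohomology only in degree $0$, and $H^0\mathcal E\simeq\mathcal M_{I,J}$. So
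$$\mathcal E\longleftarrow\tau_{\le0}\mathcal E\longrightarrow H^0\mathcal E$$
are quasi-equivalences commuting with $\langle1\rangle$, where $\tau_{\le0}$ truncates the Hom complexes. Passing to pretriangulated hulls [BK] gives a fully faithful triangulated functor $\kappa:\mathcal K_{I,J}(\mathfrak h)\to\mathcal K'$. It agrees with $G$ on $\mathcal M_{I,J}$ and intertwines $(1)$ with $\langle1\rangle$.

*Standard objects.* Let $x\in D$, and assume $\kappa\Delta_y\cong\Delta_{y^{-1}}$ for all $y<x$ in $D$. Put $\mathcal L=\mathcal K'_{<x^{-1}}$. Both $\kappa\Delta_x$ and $G\Delta_x\cong\Delta_{x^{-1}}$ are left orthogonal to $\mathcal L$. Both map to $\kappa B_{\underline x}\cong GB_{\underline x}$ with cone in $\mathcal L$, by (S2) and Lemma 5.1(b). Such a triangle is unique up to isomorphism, so $\kappa\Delta_x\cong\Delta_{x^{-1}}$.

The dual argument gives $\kappa\nabla_x\cong\nabla_{x^{-1}}$. The shifts of these objects generate $\mathcal K'$, so $\kappa$ is an equivalence. ∎

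*Proof of Theorem A.* Apply Proposition 6.2 to the inverse of the duality (K). This gives a duality $\mathcal K_{J,\emptyset}(\mathfrak h^*)\to\mathcal K_{\emptyset,J}(\mathfrak h)$. Invert it and apply Proposition 6.2 again. ∎

## 7. Proof of Theorem B

From now on we use the Soergel realization. We follow the Hodge-theoretic strategy of [EW] (see also [Pa]): deform the Lefschetz operator, factor it through smaller objects, and deduce that intersection forms are definite. The argument below needs no longest element of $W_J$.

### Characters

Call $s$ an *ascent* of $y\in W^J$ if $y<sy\in W^J$. The spherical module has $\mathbb Z[v^{\pm1}]$-basis $(m_y)_{y\in W^J}$, and
$$\underline H_sm_y=\begin{cases}m_{sy}+vm_y&s\text{ an ascent of }y,\\ m_{sy}+v^{-1}m_y&sy<y,\\ (v+v^{-1})m_y&sy\notin W^J.\end{cases}$$
The element $\underline m_x$ is the unique bar-invariant element of $m_x+\sum_{y<x}v\mathbb Z[v]m_y$ [De].

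If $s$ is an ascent of $y$, the coefficients of $\underline H_s\underline m_y$ lie in $\mathbb Z[v]$. Writing $\nu_z$ for their constant terms, we get
$$\underline H_s\underline m_y=\underline m_{sy}+\sum_{\ell(z)\le\ell(y)}\nu_z\underline m_z.\tag{7.1}$$
If $s$ is not an ascent of $y$, then
$$\underline H_s\underline m_y=(v+v^{-1})\underline m_y.\tag{7.2}$$
Indeed, the $(v+v^{-1})$-eigenspace is bar-stable. It has basis $m_z+vm_{sz}$ (for $sz<z$) and $m_z$ (for $sz\notin W^J$). So the usual triangular construction of $\underline m_y$ can be carried out inside it.

For $M\in\mathcal S_J$ define
$$\operatorname{ch}M=\sum_y\operatorname{grk}\operatorname{HOM}(\Delta_y,M)\,m_y,\qquad \operatorname{ch}'M=\sum_y\operatorname{grk}\operatorname{HOM}(M,\nabla_y)\,m_y.$$
By Lemma 2.1(b) and (4.2), both maps intertwine $B_s$ with $\underline H_s$. By Lemma 3.1(e) and triangularity, $\operatorname{ch}M$ determines $M$.

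Suppose both characters of $B_y$ equal $\underline m_y$, and both characters of $B_z$ equal $\underline m_z$. Then Lemma 3.1(c) gives
$$\operatorname{grk}\operatorname{Hom}^\bullet(B_y,B_z)\in\delta_{yz}+v\mathbb N[v].\tag{7.3}$$

### Forms

Choose $\lambda\in\mathfrak h^*$ with $\langle\lambda,\alpha_s^\vee\rangle$ zero for $s\in J$ and positive for $s\notin J$. Its stabilizer is $W_J$. If $s$ is an ascent of $x$, then $\langle x\lambda,\alpha_s^\vee\rangle>0$.

Right multiplication by $\lambda$ defines an operator $L$ on every $M\in\mathcal S_J$. It acts on the component of $xW_J$ by $x\lambda$. These eigenvalues are distinct, so the morphisms of $\mathcal S_J$ are exactly the homogeneous $R[L]$-linear maps. Put $\overline M=\mathbb R\otimes_RM$.

A *form* on $M$ is a graded, symmetric, perfect $R$-bilinear pairing for which $L$ is self-adjoint. The adjoint $f^*$ of a morphism is again a morphism.

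A form on $M$ induces one on $B_sM=R\otimes_{R^s}M(1)$ by
$$\langle f\otimes a,g\otimes b\rangle=fg\,\partial_s\langle a,b\rangle,\qquad\partial_sp=(p-sp)/\alpha_s.$$
Write $\mu=\mu_s\otimes1$ and $\delta=\delta_s\otimes1$, so that
$$\mu(f\otimes a)=fa,\qquad \delta(a)=\tfrac12(\alpha_s\otimes a+1\otimes\alpha_sa).$$
Put $\eta=\delta\mu$. Direct calculation gives $\mu^*=\delta$ and $(1\otimes f)^*=1\otimes f^*$, and
$$1\otimes\beta=s(\beta)+\langle\beta,\alpha_s^\vee\rangle\eta\quad\text{on }B_sM\qquad(\beta\in\mathfrak h^*).\tag{7.4}$$

Since $R/R^s_+R=\mathbb R[\alpha_s]/(\alpha_s^2)$ and $M$ is free, there is an exact sequence, with maps of degree $1$,
$$0\to\overline M\xrightarrow{\delta}\overline{B_sM}\xrightarrow{\mu}\overline M\to0.\tag{7.5}$$
Put $L_\zeta=L+\zeta\eta$. In (7.5) we have $\mu L_\zeta=L\mu$ and $L_\zeta\delta=\delta L$. Also $L_\zeta$ commutes with every $1\otimes f$.

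Let $V$ be a finite-dimensional graded space with a nondegenerate graded symmetric form and a self-adjoint operator $L$ of degree $2$.

* $V$ satisfies *hard Lefschetz* if every $L^i:V^{-i}\to V^i$ is bijective.
* An element of $V^{-i}$ is *primitive* if $L^{i+1}$ kills it.
* $V$ is *polarized of type $n$* if it satisfies hard Lefschetz, lives in degrees congruent to $n$ modulo $2$, and $(-1)^{(n-i)/2}\langle\xi,L^i\xi\rangle>0$ for every nonzero primitive $\xi\in V^{-i}$.

We use three standard facts. Types add under tensor product. Graded $L$-stable orthogonal summands of polarized spaces are polarized of the same type. Among self-adjoint operators satisfying hard Lefschetz, being polarized of type $n$ is an open and closed condition.

We call $M$ polarized when $\overline M$ is.

**Lemma 7.1** (cf. [EW, §5]). *If $M$ is polarized of type $n$, then $(\overline{B_sM},L_\zeta)$ is polarized of type $n+1$ for $\zeta\gg0$.*

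*Proof.* In (7.5), the image of $\delta$ is Lagrangian. Choose a homogeneous linear section $\sigma$ of $\mu$ with isotropic image. Then $\langle\sigma a,\delta b\rangle=\langle a,b\rangle$, and $L\sigma=\sigma L+\delta\epsilon$ for some linear map $\epsilon$. Put $\delta'=\zeta\delta$. Then
$$L_\zeta\sigma=\sigma L+\delta'(1+\epsilon/\zeta),\qquad L_\zeta\delta'=\delta'L.$$
Use the coordinates $(\sigma,\delta')$ and divide the form by $\zeta$. The form is now independent of $\zeta$. As $\zeta\to\infty$, we obtain the tensor product of $\overline M$ with the type $1$ space $\mathbb R[\eta]/(\eta^2)$. Openness proves the claim. ∎

### The induction

Let $P(x)$ be the conjunction of three statements.

1. $\operatorname{ch}B_x=\operatorname{ch}'B_x=\underline m_x$.
2. $B_x$ has a form polarized of type $\ell(x)$.
3. For this form, $L-x\lambda=d^*d$ for some $d:B_x\to F$ of degree $1$. Here $F$ is an orthogonal sum of objects $B_y$ with $\ell(y)<\ell(x)$, each polarized of type $\ell(x)-1$.

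Let $HL(y,s)$ say that $L_\zeta$ satisfies hard Lefschetz on $\overline{B_sB_y}$ for all $\zeta>0$, and also for $\zeta=0$ if $s$ is an ascent of $y$. By Lemma 7.1 and continuity:

> (∗) If $HL(y,s)$ holds and $B_y$ is polarized of type $n$, then $(\overline{B_sB_y},L_\zeta)$ is polarized of type $n+1$ for all these $\zeta$.

The statement $P(e)$ holds with $F=0$.

**Step 1.** *Assume $P(y)$, and that $s$ is not an ascent of $y$. Then $\mu:B_sB_y\to B_y$ has a section $\sigma$ of degree $-1$ in $\mathcal S_J$, and $HL(y,s)$ holds.*

By (7.2), $B_sB_y\cong B_y(1)\oplus B_y(-1)$. The two components of $\mu$ are endomorphisms of $B_y$ of degrees $0$ and $2$. The first is a scalar by (7.3). It is nonzero because $\mu$ is surjective in the lowest degree. This gives $\sigma$.

By (7.5), $\overline{B_sB_y}\cong\overline{B_y}\otimes\mathbb R[\eta]/(\eta^2)$ as an $\mathbb R[L,\eta]$-module. Hard Lefschetz follows for $\zeta>0$.

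**Step 2.** *Assume $P(z)$ for $\ell(z)\le\ell(y)$, that $s$ is an ascent of $y$, and $HL(y,s)$. Give $B_y$ a form polarized of type $n$. Then $N=B_sB_y$ is an orthogonal sum of $B_{sy}$ and objects $B_z$ with $\ell(z)\le\ell(y)$, all polarized of type $n+1$. Moreover, both characters of $B_{sy}$ equal $\underline m_{sy}$.*

By (∗), $N$ is polarized of type $n+1$. Fix $z$ with $\ell(z)\le\ell(y)$ and a generator $a:\Delta_z\to B_z$. Restriction along $a$,
$$\operatorname{Hom}(B_z,N)\to\operatorname{Hom}(\Delta_z,N),$$
is surjective by Lemma 3.1(b), (c). Both spaces have dimension $\nu_z$, by (7.1) and Lemma 3.1(c). So it is bijective.

Let $\phi:B_z\to N$ be nonzero of degree $0$. We first show $\overline\phi\ne0$. Put $X=\{w\in W^J:w\le z\}$, and factor $\phi$ through a map $\phi':B_z\to N_X$. The free module $\operatorname{HOM}(\Delta_z,N_X)=\operatorname{HOM}(\Delta_z,N)$ has no negative degrees. So its nonzero degree-zero element $\phi'a$ belongs to a homogeneous basis.

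Lemma 3.1(a) gives $p:N_X\to\nabla_z$ with $p\phi'a=c_z$. By the uniqueness in that lemma and Lemma 3.1(b), $\operatorname{cone}(p\phi')[-1]$ has a $\nabla$-flag.

By Lemma 2.1(e), the functor $h=\mathbb R\otimes_RH^0(-)$ takes triangles of objects with $\nabla$-flags to short exact sequences. Thus $h(p\phi')$ surjects onto $h(\nabla_z)\ne0$, so $h(\phi')\neq0$. Likewise $h(N_X)\to h(N)$ is injective. Hence $\overline\phi\ne0$.

The space $\overline{B_z}$ is generated under $L$ by primitive elements. So $\overline\phi\xi\neq0$ for some primitive $\xi$, of degree $-i$ say. The element $\overline\phi\xi$ is primitive, so $\langle\overline\phi\xi,L^i\overline\phi\xi\rangle\ne0$. Therefore $\phi^*\phi\ne0$ in $\operatorname{End}(B_z)=\mathbb R$.

Thus the symmetric form $\phi^*\psi$ on $\operatorname{Hom}(B_z,N)$ is anisotropic. An orthogonal basis splits off $\nu_z$ mutually orthogonal copies of $B_z$. Copies for different $z$ are orthogonal by (7.3).

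By (7.1), both characters of the orthogonal complement of all these copies equal $\underline m_{sy}$. By Lemma 3.1(c), its endomorphism ring is $\mathbb R$. It is therefore indecomposable, and so it is $B_{sy}$.

**Step 3.** *Assume $P(z)$ for $\ell(z)\le n$, and $HL(y,s)$ for all $s$ and all $y$ with $\ell(y)<n$. Let $\ell(x)=n$, and let $s$ be an ascent of $x$. Then $HL(x,s)$ and $P(sx)$ hold.*

Take $d:B_x\to F$ from $P(x)$. Write $F=F_\uparrow\oplus F_\downarrow$, where $F_\uparrow$ collects the summands $B_y$ for which $s$ is an ascent of $y$. Put $N=B_sB_x$, and let $d_\uparrow,d_\downarrow$ be the two components of $1\otimes d:N\to B_sF$. By (7.4),
$$L-sx\lambda=\gamma\,\mu^*\mu+d_\uparrow^*d_\uparrow+d_\downarrow^*d_\downarrow,\qquad\gamma=\langle x\lambda,\alpha_s^\vee\rangle>0.\tag{7.6}$$

By Step 1, (7.5) and Nakayama's lemma, $B_sF_\downarrow=\sigma F_\downarrow\oplus\delta F_\downarrow$. The summand $\sigma F_\downarrow$ is isotropic, because $\sigma^*\sigma$ has degree $-2$ and so vanishes by (7.3). Write
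$$d_\downarrow=\sigma d_2+\delta d_0,$$
where $d_j:N\to F_\downarrow$ is a morphism of degree $j$.

Let $\zeta\ge0$ and $i\ge1$, and suppose $\xi\in\overline N^{-i}$ satisfies $L_\zeta^i\xi=0$. Then (7.6) gives
$$0=(\gamma+\zeta)\langle\mu\xi,L^{i-1}\mu\xi\rangle+\langle d_\uparrow\xi,L_\zeta^{i-1}d_\uparrow\xi\rangle+\langle d_\downarrow\xi,L_\zeta^{i-1}d_\downarrow\xi\rangle.\tag{7.7}$$
The elements $\mu\xi$, $d_\uparrow\xi$ and $d_\downarrow\xi$ are primitive of degree $-(i-1)$.

If $\zeta>0$, all three lie in spaces polarized of type $n$, by $P(x)$ and (∗).

If $\zeta=0$, this holds for the first two, and the third term of (7.7) vanishes. Indeed, $d_0\xi\in\overline{F_\downarrow}^{-i}$ is killed by $L^i$, so it is zero by hard Lefschetz. Hence $d_\downarrow\xi$ lies in the $L$-stable isotropic subspace $\sigma\overline{F_\downarrow}$.

In both cases the nonzero terms of (7.7) have the same sign. So every term vanishes, and definiteness gives $\mu\xi=0$. By (7.5), $\xi=\delta\xi'$ with $\xi'\in\overline{B_x}^{-i-1}$ and $L^i\xi'=0$. Hard Lefschetz for $B_x$ gives $\xi'=0$. Thus $L_\zeta^i$ is injective on $\overline N^{-i}$. It is bijective onto $\overline N^i$ because the form is nondegenerate. This proves $HL(x,s)$.

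Step 2 now gives parts 1 and 2 of $P(sx)$. By (7.3), $d_0$ vanishes on the orthogonal summand $B_{sx}\subseteq N$. So $d_\downarrow$ maps $B_{sx}$ into the isotropic summand $\sigma F_\downarrow$. Restricting (7.6) to $B_{sx}$ and projecting back gives $L-sx\lambda=d'^*d'$, where
$$d'=(\sqrt\gamma\,\mu,\ d_\uparrow):B_{sx}\to B_x\oplus B_sF_\uparrow.$$
By Step 2, the target is an orthogonal sum of objects $B_z$ with $\ell(z)\le n$, polarized of type $n$. This is part 3 of $P(sx)$.

Every element of $W^J\setminus\{e\}$ has the form $sx$ with $s$ an ascent of $x$. So Steps 1 and 3 prove all the statements $P(x)$ and $HL(x,s)$ by induction on length. Theorem B follows. ∎

The proof also establishes hard Lefschetz and the Hodge–Riemann relations on $\overline{B_x}$ for every $J$.

## 8. Proof of Theorem C

Call a complex *linear* if its $i$-th term is a sum of objects $B_y(i)$.

**Lemma 8.1.** *For $x\in W^J$, the objects $\Delta_x$ and $\nabla_x$ are isomorphic to linear complexes in $K^b(\mathcal S_J)$, and hence in $\mathcal K_{I,J}$.*

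*Proof.* Let $\mathcal U$ be the extension closure of the objects $B_y(j)[-i]$ with $j\le i$. Let $\mathcal V$ be the extension closure of those with $j\ge i$. The minimal complex of an object is a summand of every complex representing it. So it suffices to show $\Delta_x\in\mathcal U\cap\mathcal V$.

If $s$ is an ascent of $y$, then $\Delta_sB_y=[B_sB_y\to B_y(1)]$ is linear by Step 2 of §7. Otherwise $\Delta_sB_y\cong B_y(-1)$ by Step 1. So $\Delta_s\mathcal U\subseteq\mathcal U$, and $\Delta_x\in\mathcal U$.

By Theorem B, the cone of $\Delta_x\to B_x$ is an iterated extension of objects $\Delta_y(n)$ with $y<x$ and $n\ge1$. Thus $\Delta_x$ is an iterated extension of $B_x$ and the objects $\Delta_y(n)[-1]$. Induction gives $\Delta_x\in\mathcal V$.

For $\nabla_x$, exchange the roles of $\mathcal U$ and $\mathcal V$. ∎

**Part (1).** Put $\mathbf B=\bigoplus_{x\in X}B_x$ and $A=A_{I,J}(X)$. By (7.3), $A$ is nonnegatively graded with $A_0=\mathbb R^X$. The functor $\operatorname{Hom}^\bullet(\mathbf B,-)$ identifies $\mathcal K_X$ with the bounded homotopy category of finitely generated graded projective right $A$-modules.

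By purity, $\nabla_x$ is a projective resolution of $V_x=\operatorname{HOM}(\mathbf B,\nabla_x)$. By Lemma 3.1, the projective module attached to $B_x$ surjects onto $V_x$, with kernel filtered by shifts of the $V_y$ with $y<x$. Also $\operatorname{HOM}(B_y,\nabla_x)$ vanishes unless $y\ge x$, and is $\mathbb R$ for $y=x$.

Thus $A$ is quasi-hereditary for the reversed Bruhat order, with standard modules $V_x$. In particular $\mathcal K_X$ is the bounded derived category of finite-dimensional graded $A$-modules. The left standard modules are $\operatorname{HOM}(\Delta_x,\mathbf B)$.

By Lemma 8.1, both families have linear projective resolutions. A graded quasi-hereditary algebra with this property is Koszul [ADL, Theorem 1].

**Tilting modules.** Let $T_x$ be the indecomposable graded tilting module whose standard filtration contains $V_x$ once, unshifted, and otherwise only shifts of $V_y$ with $y>x$. The Ringel dual of $A$ is $\operatorname{End}^\bullet(\bigoplus_xT_x)$.

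An indecomposable $T\in\mathcal K_X$ is isomorphic to $T_x$ provided that, for all $y\in X$:

* **(T1)** $\operatorname{HOM}(\Delta_y,T)$ and $\operatorname{HOM}(\nabla_y,T)$ are pure.
* **(T2)** $\operatorname{HOM}(\Delta_y,T)$ is zero for $y\not\ge x$, and is $\mathbb R$ in degree $0$ for $y=x$.

Indeed, Lemma 3.1(b) shows that $T$ is a module with a standard filtration of the required shape. It satisfies $\operatorname{Ext}^1(V_y,T)=0$ for all $y$, so it is tilting.

**Part (2).** Let $S_x$ be the simple $A$-module at $x$, in degree $0$. Then $\operatorname{HOM}(B_y,S_x)=\delta_{xy}\mathbb R$. A linear complex is an iterated extension of objects $B_z\langle n\rangle$. So for $y\in X$, Lemma 8.1 gives
$$\operatorname{Hom}(\Delta_y,S_x\langle n\rangle[i])=0=\operatorname{Hom}(\nabla_y,S_x\langle n\rangle[i])\qquad(i\ne0).$$
Since $\Delta_y\to B_y$ has cone in $\mathcal K_{<y}$, the space $\operatorname{HOM}(\Delta_y,S_x)$ vanishes for $y\not\ge x$. For $y=x$ it is $\mathbb R$ in bidegree $(0,0)$.

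Identify $\mathfrak h^*$ with $\mathfrak h$. The duality $\kappa$ of Theorem A restricts to an equivalence between the subcategories for $X$ and $X^{-1}$, and it turns $\langle n\rangle$ into $(n)$. So $\kappa S_x$ satisfies (T1) and (T2), and $\kappa S_x\cong T_{x^{-1}}$. By Koszulity,
$$E(A)=\bigoplus_n\operatorname{Hom}(A_0,A_0\langle n\rangle)\cong\operatorname{End}^\bullet\Big(\bigoplus_{x\in X}T_{x^{-1}}\Big).$$
This is the Ringel dual of $A_{J,I}(X^{-1})$.

**Part (3).** Let $W$ be finite. Write $u^*=w_0uw_0$, and let $w_I,w_J$ be the longest elements of $W_I,W_J$. By part (2), it suffices to show that the Ringel dual of $A_{I^*,J}$ is $A_{I,J}$ for all $I,J$.

As in [BBM], we convolve with the longest element. Let $q'$ be the quotient functor for $(I^*,J)$, and define
$$G:K^b(\mathcal S_J)\to\mathcal K_{I^*,J},\qquad GM=q'(\nabla_{w_0}M)\langle-\ell(w_I)\rangle(-\ell(w_J)).$$
We check the conditions of Lemma 5.3, with $\{1\}=(1)$.

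Since $\nabla_{w_0}$ is invertible, $\operatorname{HOM}(\nabla_{w_0},\nabla_{w_0})$ is free on the identity for both actions of $R$. So tensoring with $\nabla_{w_0}$ is semilinear for a graded automorphism of $R$. This gives condition (1).

Lemma 2.1(a) gives $\nabla_{w_0}B_s\cong\nabla_{w_0s}B_s(1)\cong B_{s^*}\nabla_{w_0s}(1)$. This gives condition (2).

For $u\in W_I$ we have $\Delta_{u^*}\nabla_{w_0}\cong\nabla_{w_0u}\cong\nabla_{w_0}\Delta_u$. Hence, for $x,y\in D_{I,J}$,
$$\operatorname{HOM}(\Delta_{u^*}\nabla_{w_0}\Delta_x,\nabla_{w_0}\nabla_y)\cong\operatorname{HOM}(\Delta_{ux},\nabla_y)$$
in $K^b(\mathcal S_J)$. Proposition 5.2 for $(I^*,J)$ now gives condition (3). So $G$ is fully faithful on $\mathcal M_{I,J}$.

The map $x\mapsto\hat x=w_0w_Ixw_J$ is an order-reversing bijection $D_{I,J}\to D_{I^*,J}$, and $w_0x=w_{I^*}\hat xw_J$. By Lemma 5.1(b), $G\Delta_x\cong\nabla_{\hat x}$.

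Let $M$ be a Bott–Samelson object. By Lemma 5.1(a), $GM$ has a flag with factors $G\Delta_y\cong\nabla_{\hat y}$, and another with factors $G\nabla_y$. The first flag shows that every $\operatorname{HOM}(\Delta_z,GM)$ is pure. The second, together with condition (3), shows that every $\operatorname{HOM}(\nabla_z,GM)$ is pure. So (T1) holds for $GM$, and hence for the summands $GB_x$.

The cone of $\nabla_{\hat x}\cong G\Delta_x\to GB_x$ is built from shifts of the $\nabla_{\hat y}$ with $\hat y>\hat x$. This gives (T2). Thus $GB_x\cong T_{\hat x}$, and full faithfulness identifies $A_{I,J}$ with the Ringel dual of $A_{I^*,J}$. ∎
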